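\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}\newcommand{\F}{\mathcal F}
\newcommand{\bu}{\mathbf u}\newcommand{\bff}{\mathbf f}
\newcommand{\Hrad}{H^1_{\mathrm{rad}}}
\def\im{{\rm i}}
\def\<{\langle}\def\>{\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Relaxation of solutions of nonlinear Schr\"odinger equations near a minimal mass ground state}
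\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotic behavior of all radial solutions of a nonlinear Schr\"odinger equation in $\R^3$ which stay near a minimal mass ground state: each is asymptotic in $H^1$ to a ground state plus a free wave. In particular, the solutions oscillating in the potential well relax to a stable ground state, as conjectured by Marzuola, Raynor and Simpson. The result holds for every analytic nonlinearity satisfying the usual spectral assumption. No Fermi Golden Rule and no genericity are assumed. The main point is that a slow oscillation necessarily radiates. After continuation to complex time, the radiation amplitude becomes an analytic function of the frequency, whose value at zero frequency is a nonzero multiple of the coefficient of the exponential tail of the ground state.

\medskip\noindent\textbf{\textit{Keywords---}} Nonlinear Schr\"odinger equation; ground states; radiation damping; Fermi Golden Rule
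\end{abstract}

\tableofcontents

\section{Introduction}

We study radial finite energy solutions of the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\im\partial_tu=-\Delta u+g(|u|^2)u,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
The function $g:[0,\infty)\to\R$ is real analytic, also at $0$, with $g(0)=0$ and $|g^{(n)}(s)|\le Cs^{2-n}$ for $s\ge1$ and $n\le3$. We suppose that there is a $C^2$ branch $\omega\mapsto\phi_\omega\in\Hrad$ of positive solutions of
\[
-\Delta\phi_\omega+\omega\phi_\omega+g(\phi_\omega^2)\phi_\omega=0,
\]
defined near some $\omega_*>0$, and that
\begin{equation}\label{min}
q'(\omega_*)=0,\quad q''(\omega_*)>0,\qquad\text{where }q(\omega):=\tfrac12\|\phi_\omega\|_{L^2}^2 .
\end{equation}

\begin{remark}
The model cases are the saturated nonlinearity $g(s)=-s/(1+s)$ and the cubic--quintic one $g(s)=-s+s^2$. The setting is that of Cuccagna and Maeda \cite{CM}, except that we require analyticity and allow energy critical growth.
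\end{remark}

The ground states $e^{\im\omega t}\phi_\omega$ are orbitally stable for $\omega>\omega_*$ and unstable for $\omega<\omega_*$ \cite{GSS}. Comech and Pelinovsky \cite{CP} proved that $\phi_{\omega_*}$ is unstable too. Formal and numerical studies \cite{PAK,BG,MRS} found that perturbations of $\phi_{\omega_*}$ which carry enough mass oscillate slowly around the stable branch. Marzuola, Raynor and Simpson \cite{MRS} conjectured that radiation damps these oscillations and selects a stable ground state. Cuccagna and Maeda \cite{CM} showed that the oscillations persist longer than any negative power of their size, and left the asymptotic behavior open. We also mention the special perturbations of $\phi_{\omega_*}$ constructed in \cite{Mar}, and the description of the flow near a nondegenerate unstable branch in \cite{CTZ}.

The theory of radiation damping \cite{Sigal,BP,SW,GS,Cu} rests on the Fermi Golden Rule (FGR). This is the condition that a certain coefficient is nonzero, namely the one coupling the continuous spectrum to the first harmonic of the oscillation which reaches it. It is usually a hypothesis, and has been checked only at low order or for generic parameters; see \cite{CMs,CM34}. Near $\omega_*$ the frequency of the oscillation tends to $0$. So the order of the FGR tends to infinity, there are infinitely many conditions to check, and harmonics cross the edge of the continuous spectrum infinitely often. Moreover, the oscillations are fully nonlinear and include orbits close to a separatrix.

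We prove that no condition of this kind is needed.

\begin{theorem}[informal]\label{thm:informal}
Suppose that the linearization at $\phi_{\omega_*}$ satisfies the spectral assumption of \cite{CM}. Then every radial solution which stays near the orbit of $\phi_{\omega_*}$ for $t\ge0$ satisfies
\[
u(t)=e^{\im\gamma(t)}\phi_{\omega_\infty}+e^{\im t\Delta}u_++o(1)\quad\text{in }H^1\text{ as }t\to+\infty .
\]
This applies, with $\omega_\infty>\omega_*$, to all solutions trapped in the potential well. Among them are those with data $\phi_{\omega_*}+\eta v$, where $\Re\int v\phi_{\omega_*}>0$ and $\eta>0$ is small.
\end{theorem}

\noindent The precise statements are Theorems \ref{thm:main} and \ref{thm:well} and Corollary \ref{cor:main}.

\begin{remark}
The spectral assumption remains a hypothesis, as in \cite{CM}. We obtain no rate of convergence, and we say nothing about a solution after it has left the neighborhood of $\phi_{\omega_*}$.
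\end{remark}

Let us describe the proof. The modulated frequency approximately obeys Newton's equation in a cubic potential. The solutions of that equation are elliptic functions, with poles far from the real axis. Near a pole all harmonics have comparable size. As the amplitude tends to zero, the solution is described there by a solution $W(s)$, $s=\im t$, of the complexified NLS in a half plane. We show that $W$ is the Laplace transform of a function $\hat W(\lambda)$, analytic in a sector. For $\lambda<\omega_*$, the first component of $\hat W(\lambda)$ has a tail
\[
-\Gamma(\lambda)\,e^{-\sqrt{\omega_*-\lambda}\,|x|}/|x| .
\]
For $\lambda>\omega_*$, the same function $\Gamma(\lambda)$ is the amplitude of the radiation. If there is no radiation, then $\Gamma$ vanishes on an interval, hence identically. But the first component of $\hat W(0)$ is a nonzero multiple of $\phi_{\omega_*}$, whose tail does not vanish. This contradiction is the Liouville theorem of Section \ref{sec:liouville}, and it takes the place of the FGR.

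By compactness, it implies that a solution whose incoming and outgoing waves are smaller than $e^{-1.02\,\omega_*y}$ for a long time is analytic in the strip $|\Im t|<y$, up to an exponentially small error. Since those waves are square integrable in time, the radiating part of the nonlinearity is in $L^r_t$ for some $r<4$. This is enough for scattering.

Several ingredients have precedents. Passing to an inner equation at a complex singularity goes back to Segur and Kruskal \cite{SK}. It was made rigorous for Klein--Gordon breathers by Gomide, Guardia, Seara and Zeng \cite{GGSZ}, whose obstruction is a Stokes constant that is nonzero for generic nonlinearities. The convolution equations in the Borel plane are standard, see \cite{Costin}. The reduction of asymptotic stability to a Liouville theorem is due to Martel and Merle \cite{MM}, and we use the forward and backward Duhamel formulas together as Tao does in \cite{Tao}. To our knowledge, the unconditional non-vanishing of $\Gamma$ is new.

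Section \ref{sec:setup} contains the framework and the main results. In Section \ref{sec:liouville} we prove the Liouville theorem, in Section \ref{sec:strip} the analyticity in time, and in Section \ref{sec:relax} the main results. The elementary Lemmas \ref{lem:green}--\ref{lem:nonlin} are proved in the appendix.

\section{Set up and Main result}\label{sec:setup}

\subsection{Notation}
\begin{itemize}
\item By scaling we assume $\omega_*=1$. We set $\phi=\phi_1$, $\mathcal T=\{e^{\im\gamma}\phi:\gamma\in\R\}$, $\Phi_\omega={}^t(\phi_\omega,\phi_\omega)$ and $\Phi=\Phi_1$. All functions of $x$ are radial, and $\<f,h\>=\int fh\,dx$ is bilinear. Mass and energy are
\[
Q(u)=\tfrac12\|u\|_{L^2}^2,\qquad E(u)=\tfrac12\|\nabla u\|_{L^2}^2+\tfrac12\int\!\!\int_0^{|u|^2}g(s)\,ds\,dx .
\]
Solutions are understood in $C_tH^1\cap L^2_{t,\mathrm{loc}}W^{1,6}$.

\item $\sigma_1,\sigma_3$ are the Pauli matrices, $H_0=-\Delta+1$ and $\F(u,v)=g(uv)\,{}^t(u,v)$. The map $\F$ is defined on \emph{real} vectors ${}^t(u,\bar u)$, and it is holomorphic in an $L^\infty$ neighborhood of $\Phi$. For $\bu=e^{-\im t\sigma_3}\,{}^t(u,\bar u)$, equation \eqref{nls} reads
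\begin{equation}\label{vec}
\im\sigma_3\partial_t\bu=H_0\bu+\F(\bu).
\end{equation}

\item Let $\beta=1/20$ and $|f|_1=|f|+|\nabla f|$. We use the spaces $\B^k=\{f:e^{\beta\<x\>}f\in H^k\}$, $Z_0=W^{1,10}\cap W^{1,\infty}$ and
\[
Z=\{|f|_1\in L^6+L^\infty\},\quad Y=W^{1,10/9}\cap W^{1,6/5},\quad Y_1=W^{1,1}\cap W^{1,6/5}.
\]
Then $\B^3\subset Z_0\subset Z\subset L^\infty$ and $\B^1\subset Y_1\subset Y\subset L^2$. For an interval $I$, the norm $\|f\|_{X,I}$ is the supremum of $\|f\|_{L^2(J,X)}$ over unit intervals $J\subset I$.

\item Multipliers in time are defined by $\eta(D)e^{-\im\lambda t}=\eta(\lambda)e^{-\im\lambda t}$. On holomorphic functions they act along the lines $\Im t=\text{const}$. We fix even cutoffs $\chi\in C_c^\infty(-\frac12,\frac12)$, equal to $1$ on $[-\frac14,\frac14]$, and $\psi\in C_c^\infty(-0.99,0.99)$, equal to $1$ on $[-0.98,0.98]$. We also set
\[
\Lambda_0=0.97,\qquad\Lambda=1.01,\qquad\Lambda'=1.02 .
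\]
\end{itemize}

\subsection{The linearized operator}

Set $V=\F'(\Phi)$ and $\mathcal H=\sigma_3(H_0+V)$. Its scalar components are $L_-=H_0+g(\phi^2)$ and $L_+=L_-+2g'(\phi^2)\phi^2$. The following is the spectral assumption of \cite{CM}. It is in force throughout.

\begin{assumption}\label{ass}
On radial functions, $0$ is the only eigenvalue of $\mathcal H$, embedded ones included, and $\ker\mathcal H=\C\sigma_3\Phi$. The points $\pm1$ are not resonances: $\mathcal HW=\pm W$ has no nonzero solution which is $O(|x|^{-1})$ at infinity.
\end{assumption}

Thus $L_+$ is invertible, and $\omega\mapsto\phi_\omega\in\B^3$ is holomorphic near $1$ by the implicit function theorem. Since $\phi>0$, we have $L_-\ge0$ with kernel $\C\phi$. The functions $\phi$ and $\nabla\phi$ are $O(e^{-b|x|})$ for all $b<1$. We have $L_+\partial_\omega\phi=-\phi$ and, by \eqref{min}, $\partial_\omega\phi\perp\phi$. So we can define
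\[
\alpha=L_-^{-1}\partial_\omega\phi\in\phi^\perp,\qquad A=\<\partial_\omega\phi,\alpha\>>0 .
\]

The operator $L_+$ has exactly one negative eigenvalue. It has at least one, since $\<L_+\partial_\omega\phi,\partial_\omega\phi\>=0$ and $L_+\partial_\omega\phi\ne0$. If it had two, it would be negative on some vector of $\phi^\perp$. Then $L_-^{1/2}L_+L_-^{1/2}$ would have a negative eigenvalue, and $\mathcal H$ a nonreal one.

Let $\varphi>0$ be the corresponding eigenfunction. Then $\<\partial_\omega\phi,\varphi\>>0$, so every $u$ near $\mathcal T$ can be written uniquely as
\begin{equation}\label{coord}
u=e^{\im\gamma}(\phi_{\omega(u)}+w),\qquad\Re w\perp\varphi,\quad\Im w\perp\phi ,
\end{equation}
with $w$ small. Set $d(\omega)=E(\phi_\omega)+\omega q(\omega)$. Taylor's formula gives
\begin{equation}\label{coerc}
E(u)+\omega(u)Q(u)\ge d(\omega(u))+c\|w\|_{H^1}^2 .
\end{equation}

\subsection{Green operators and nonlinear estimates}

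The retarded and advanced Green operators of \eqref{vec}, truncated at distance $\ell\ge8$, are
\[
G_\ell^\pm f(t)=\mp\im\sigma_3\int_{\pm\tau>0}\chi(\tau/\ell)e^{-\im\tau\sigma_3H_0}f(t-\tau)\,d\tau,\qquad G^\pm=G^\pm_\infty .
\]
The symbol of $G^\pm$ is $-R_0(\lambda\pm\im0)$, where $R_0(\lambda)=(H_0-\lambda\sigma_3)^{-1}$. In particular $G^\pm\F(\Phi)=\Phi$. Let $r=|x|$, $|f|\lesssim e^{-br}$ and $0\le\Re\kappa<b$. Then
\begin{equation}\label{tail}
\begin{aligned}
r(-\Delta+\kappa^2)^{-1}f(r)&=e^{-\kappa r}\Gamma-\int_r^\infty\frac{\sinh\kappa(\rho-r)}{\kappa}f(\rho)\rho\,d\rho,\\
\Gamma&=\int_0^\infty\frac{\sinh\kappa\rho}{\kappa}f(\rho)\rho\,d\rho .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:green}
The following hold uniformly in $\ell\in[8,\infty]$.
\begin{enumerate}
\item $\|G_\ell^\pm f\|_{Z,\R}\lesssim\|f\|_{Y,\R}$.
\item The kernel of $G^\pm_\ell$ is $O(\<t\>^{-6/5})$ in $\mathcal L(\B^1,H^1+Z_0)$. For $\eta\in C_c^\infty(\R)$, the kernel of $G_\ell^\pm\eta(D)$ is $O(\<t\>^{-6/5})$ in $\mathcal L(\B^1,Z_0)$.
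\item $G^+\psi(D)=G^-\psi(D)$. The kernel of this operator is entire and rapidly decreasing on horizontal strips, in $\mathcal L(\B^1,\B^3)$, $\mathcal L(H^{-1},H^1)$ and $\mathcal L(L^{6/5})$. The kernel of $(G^\pm-G_\ell^\pm)\psi(D)$ is $O(\ell^{-N}\<t\>^{-N})$ in $\mathcal L(L^2,Z)$ for all $N$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:wiener}
The function $R_0(\lambda)\in\mathcal L(\B^1,Z_0)$ extends continuously from $\Im\lambda>0$ to $\Im\lambda\ge0$. There $1+VR_0(\lambda)$ is invertible in $\B^1$ for $\lambda\ne0$. If $\eta\in C_c^\infty(\R)$ equals $1$ near $0$, there is $\mathcal K\in L^1(\R,\mathcal L(\B^1))$ such that
\[
1-\eta(D)=(1-\eta(D)+\mathcal K*)(1-VG^+).
\]
\end{lemma}

\begin{lemma}\label{lem:nonlin}
Let $U$ and $w=w_2+w_3$ be real, with $\|U-\Phi\|_{\B^3}+\|w\|_{H^1}\lesssim1$. Then $\mathcal R=\F(U+w)-\F(U)-\F'(U)w$ satisfies
\[
\|\mathcal R\|_{Y_1}\lesssim\|w\|_{H^1}\|w\|_Z,\qquad
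\|\mathcal R\|_Y\lesssim\|w\|_{L^\infty}^{2/5}\|w_2\|_{Z_0}+\|w\|_{H^1}\|w_3\|_Z .
\]
\end{lemma}

\subsection{Main theorems}

\begin{theorem}\label{thm:main}
There is $\epsilon_0>0$ with the following property. Let $u$ be a radial solution of \eqref{nls} with $\mathrm{dist}_{H^1}(u(t),\mathcal T)\le\epsilon_0$ for all $t\ge0$. Then there are $\omega_\infty$ near $\omega_*$, $u_+\in\Hrad$ and a continuous real function $\gamma$ such that
\begin{equation}\label{scatter}
\lim_{t\to+\infty}\|u(t)-e^{\im\gamma(t)}\phi_{\omega_\infty}-e^{\im t\Delta}u_+\|_{H^1}=0 .
\end{equation}
Moreover,
\begin{equation}\label{decouple}
Q(u)=q(\omega_\infty)+Q(u_+),\qquad E(u)=E(\phi_{\omega_\infty})+\tfrac12\|\nabla u_+\|_{L^2}^2 .
\end{equation}
\end{theorem}

When $\mu^2:=Q(u)-q(\omega_*)$ is positive and small, let $\omega_-<\omega_*<\omega_+$ be the roots of $q(\omega)=Q(u)$ near $\omega_*$. The \emph{potential well} is the open set
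\[
\mathcal U=\{u\in\Hrad:\ \mathrm{dist}_{H^1}(u,\mathcal T)<\epsilon_0,\ 0<\mu<\mu_0,\ E(u)<E(\phi_{\omega_-}),\ \omega(u)>\omega_-\}.
\]

\begin{theorem}\label{thm:well}
Let $\epsilon_0$ and then $\mu_0$ be small. Every solution with $u(0)\in\mathcal U$ is global and satisfies \eqref{scatter}, with
\[
\omega_*<\omega_\infty\le\omega_+,\qquad\omega_+-\omega_\infty\lesssim\mu^2,\qquad\|u_+\|_{H^1}^2\lesssim\mu^3 .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item Every $\phi_\omega$ with $\omega>\omega_*$ close to $\omega_*$ is asymptotically stable in $\Hrad$.
\item There is $c>0$ such that $u_0\in\mathcal U$ whenever $0<\mu<\mu_0$ and $\|u_0-\phi\|_{H^1}\le c\mu^{3/2}$. This holds for $u_0=\phi+\eta v$ if $v\in\Hrad$, $\Re\<v,\phi\>>0$ and $\eta>0$ is small.
\item Every solution with $Q(u)<q(\omega_*)$ leaves the $\epsilon_0$--neighborhood of $\mathcal T$.
\item A solution which stays in this neighborhood, and is periodic or almost periodic in $H^1$ modulo a phase, is a ground state.
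\end{enumerate}
\end{corollary}

\begin{remark}
By the energy expansion in \cite{CM}, the oscillating data studied there belong to $\mathcal U$ when their continuous component is at most a small multiple of $\mu^{3/2}$. Statement 1 has no exceptional frequencies. Statement 3 was predicted in \cite{CM} on the basis of soliton resolution.
\end{remark}

\section{A Liouville theorem in complex time}\label{sec:liouville}

In this section $s=\im t$ and $\sigma=\Re s$, and a prime on a function of $s$ denotes $\partial_s$. Thus $\eta(D)e^{-\lambda s}=\eta(\lambda)e^{-\lambda s}$.

\subsection{Modulation coordinates}\label{sec:mod}

Let $U={}^t(u,v)$ be a holomorphic function of $s$ such that, at each point, $e^{-\gamma\sigma_3}U$ is close to $\Phi$ for some $\gamma\in\C$. We set
\[
\Theta=\Theta[U]:=\tfrac12\log\frac{\<u,\phi\>}{\<v,\phi\>},\qquad U=e^{\Theta\sigma_3}\,{}^t(p+m,p-m),
\]
so that $\<m,\phi\>=0$. We also set $a=\Theta'$, $\xi=p-\phi_{1+a}$ and
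\[
M=\tfrac12\<u,v\>=\tfrac12\<p,p\>-\tfrac12\<m,m\> .
\]
Write $(H_0+\sigma_3\partial_s)U+\F(U)=e^{\Theta\sigma_3}\,{}^t(\mathcal E_1+\mathcal E_2,\mathcal E_1-\mathcal E_2)$. Then
\begin{align*}
(H_0+a)p+g(p^2-m^2)p+m'&=\mathcal E_1,\\
(H_0+a)m+g(p^2-m^2)m+p'&=\mathcal E_2 .
\end{align*}
Hence $M'=\<p,\mathcal E_2\>-\<m,\mathcal E_1\>$, and
\begin{equation}\label{mod}
L_+\xi+m'=N_1+\mathcal E_1,\qquad L_-m+a'\partial_\omega\phi_{1+a}+\xi'=N_2+\mathcal E_2 .
\end{equation}
Here $N_1,N_2$ are holomorphic functions of $(a,\xi,m)$ with
\[
\|N_1\|\lesssim|a|\|\xi\|+\|\xi\|^2+\|m\|^2,\qquad\|N_2\|\lesssim\|m\|(|a|+\|\xi\|+\|m\|).
\]
We may measure $\xi,m$ in $H^2$ and $N_j,\mathcal E_j$ in $L^2$, or else in $\B^3$ and $\B^1$ respectively. The next lemma holds for both choices.

\begin{lemma}\label{lem:slow}
There is $\delta_0>0$ with the following property. Let $\Omega\subset\C$ be convex and open, and let $\Omega_\varrho$ be the set of its points at distance at least $\varrho\ge1$ from the boundary. Assume $|a|+\|\xi\|+\|m\|\le\delta_0$ in $\Omega$ and, for some constants $M_0,K$,
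\[
\|\mathcal E_1\|+\|\mathcal E_2\|+|M-M_0|\le Ke^{-\varrho/K}\quad\text{in }\Omega_\varrho .
\]
\begin{enumerate}
\item If $\mathrm{diam}\,a(\Omega_\varrho)\lesssim\varrho^{-n}$ for some $n\ge0$ and all $\varrho$, then $\|m\|\lesssim\varrho^{-n-1}$ and $\|\xi\|\lesssim\varrho^{-n-2}$ in $\Omega_\varrho$.
\item The hypothesis of statement 1 holds with $n=3/2$, with a constant independent of $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $m\perp\phi$, we can invert $L_\pm$ in \eqref{mod} and absorb the small terms. We get
\begin{align*}
\|\xi\|+\|m\|&\lesssim|a'|+\|\xi'\|+\|m'\|+\|\mathcal E_1\|+\|\mathcal E_2\|,\\
\|\xi\|&\lesssim\|m'\|+\|m\|^2+\|\mathcal E_1\| .
\end{align*}
By Cauchy's estimate, the first inequality improves a bound $\|\xi\|+\|m\|\lesssim\varrho^{-k}$ to $\varrho^{-\min(k,n)-1}$. Starting from $k=0$ we reach $k=n+1$. The second inequality then gives statement 1.

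It follows that $|q(1+a)-M_0|\lesssim\varrho^{-n-2}$ in $\Omega_\varrho$. In a suitable local coordinate $z=z(a)$ we have $q(1+a)=q(1)+z^2$. A connected set on which $|z^2-z_0^2|\le\eta$ has diameter at most $4\sqrt\eta$. So the hypothesis of statement 1 for $n$ implies the one for $(n+2)/2$. It holds for $n=0$, hence for $n=1$ and for $n=3/2$.
\end{proof}

\subsection{Statement and first reductions}

We consider bounded holomorphic functions in a half plane $\sigma>\bar\sigma$, and we increase $\bar\sigma$ freely. Such a function has spectrum in $[0,\infty)$. Its spectrum is in $[b,\infty)$ if and only if it is $O(e^{-b\sigma})$. By the Phragm\'en--Lindel\"of principle it is enough to check this bound against test functions of $x$, so the property does not depend on the norm. We write $f\equiv h$ if $f-h=O(e^{-\Lambda\sigma})$.

\begin{theorem}\label{thm:liouville}
Let $W$ and $f$ be bounded and holomorphic in $\sigma>\bar\sigma$, with values in $L^\infty$ and $\B^1$ respectively, and tending to $0$ uniformly as $\sigma\to\infty$. Suppose that
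\begin{equation}\label{inner}
W\equiv G^+f\equiv G^-f,\qquad f\equiv\F(\Phi+W)-\F(\Phi).
\end{equation}
Then $W\equiv0$.
\end{theorem}

The proof takes the rest of this section. Fix $\eta_0\in C_c^\infty(-\frac12,2)$ equal to $1$ on $[-\frac14,\Lambda]$. We may replace $W$ by $G^+\eta_0(D)f$, since the two are equivalent. The second component of $R_0(\lambda)$ is $(H_0+\lambda)^{-1}$, so $W$ now takes values in
\[
\mathcal Z=Z_0\times\B^3,
\]
and tends to $0$ in this space. Both components of $\F(u,v)$ contain the factor $v$. Hence
\[
\mathcal N(W)=\F(\Phi+W)-\F(\Phi)-VW
\]
is holomorphic from a ball of $\mathcal Z$ to $\B^1$, and it vanishes to second order at $0$.

The function $U=\Phi+\chi(D)W=\Phi+G^+\chi(D)f$ takes values in $\B^3$. Since $(1-\chi(D))W$ and $(1-\chi(D))f$ are $O(e^{-\sigma/4})$, the coordinates of $U$ satisfy \eqref{mod} with $\mathcal E_j=O(e^{-\sigma/4})$. They tend to $0$ as $\sigma\to\infty$. So $M=q(1)+O(e^{-\sigma/4})$, and Lemma \ref{lem:slow} gives
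\begin{equation}\label{first}
a=O(\sigma^{-3/2}),\qquad m=O(\sigma^{-5/2}),\qquad\xi=O(\sigma^{-7/2}).
\end{equation}

Give $a,m,\xi$ the \emph{weights} $2,3,4$, and let each derivative add $1$. A term of \emph{order} $j$ is a holomorphic function of those variables which have weight at most $j$, whose Taylor series contains only monomials of total weight at least $j$. Up to errors $O(e^{-\sigma/4})$ we have
\begin{equation}\label{red}
m=-a'\alpha+\mathcal R_m,\qquad\xi=-L_+^{-1}m'+\mathcal R_\xi,\qquad a''=6c_0a^2+\mathcal R_a,
\end{equation}
where $c_0=q''(1)/(12A)$, and $\mathcal R_m,\mathcal R_\xi,\mathcal R_a$ have order $5,6,6$. Indeed, the first two equations are \eqref{mod}. Modulo terms of order $6$, they give $\<\phi,\xi\>=\<\partial_\omega\phi,m'\>=-Aa''$, while $M-q(1)=\frac12q''(1)a^2+\<\phi,\xi\>$. This gives the third equation.

\subsection{Leading asymptotics}

\begin{lemma}\label{lem:lead}
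After a complex translation of $s$, there is $\iota\in\{0,1\}$ such that
\[
c_0a=\iota s^{-2}+O(\sigma^{-4}),\qquad m=O(\sigma^{-3}),\qquad\xi=O(\sigma^{-4}).
\]
\end{lemma}

\begin{proof}
Put $b=c_0a$ and $K(\sigma)=\sigma^2\sup_{\Re s\ge\sigma}|b|$. By \eqref{first} we have $b''=6b^2+O(\sigma^{-9/2})$. Cauchy's estimate for $b''$ gives $K(\sigma)^2\lesssim K(\sigma/2)+1$, so $K$ is bounded. By Lemma \ref{lem:slow} with $n=2$, each variable of weight $j$ is $O(\sigma^{-j})$. Therefore
\begin{equation}\label{ode}
b''=6b^2+O(\sigma^{-6}),\qquad(b')^2=4b^3+O(\sigma^{-8}).
\end{equation}
The second relation comes from integrating the first along horizontal rays.

Suppose first that $K\to0$. Integrating twice, we see that $\bar K(\sigma)=\sup_{[\sigma,\infty)}K$ satisfies $\bar K\le\bar K^2+C\sigma^{-2}$. So $b=O(\sigma^{-4})$, which is the case $\iota=0$.

Otherwise there are $K_0$ and points with arbitrarily large $\sigma$ at which $z=b^{-1/2}$ satisfies $|z|\le K_0\sigma$. Start from one of them and move horizontally to the right. As long as $|z|\le(K_0+3)\sigma$, \eqref{ode} gives $z'=1+O(\sigma^{-2})$, for a suitable choice of the root. So this bound persists, and $z=s-s_1+O(\sigma^{-1})$ on the ray for some $s_1\in\C$. We translate so that $s_1=0$.

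Integrating the same equation along vertical segments, we see that $b_1=b-s^{-2}$ is $O(\sigma^{-4})$ on every horizontal ray, with a constant depending on the ray. To make the constant uniform, use
\[
b_1''=12s^{-2}b_1+6b_1^2+O(\sigma^{-6}).
\]
On a fixed ray let $K_1(\sigma)$ be the supremum of $(\Re s)^4|b_1|$ over $\Re s\ge\sigma$. Two integrations give
\[
K_1\le\tfrac{12}{20}K_1+\tfrac6{20}\sigma^{-2}K_1^2+C,
\]
with $C$ independent of the ray. Thus $K_1\le3C$ for large $\sigma$. By continuity, $K_1\le4C$ for all $\sigma\ge\bar\sigma$, with $\bar\sigma$ independent of the ray.
\end{proof}

\subsection{The Borel transform}

Under the correspondence $h(s)=\int e^{-\lambda s}\hat h(\lambda)\,d\lambda$, the operator $\partial_s$ becomes $-\lambda$ and $s^{-n}$ becomes $\lambda^{n-1}/(n-1)!$. Products become convolutions $\int_0^\lambda$. If $\mathcal N$ is holomorphic and $\mathcal N(0)=0$, we denote by $\hat{\mathcal N}$ the convolution series obtained from its Taylor series. It converges on all continuous functions. The Laplace transform over $[0,b]$ turns $\hat{\mathcal N}$ into $\mathcal N$, up to $O(e^{-b\sigma})$. A continuous function on $[0,b]$ whose Laplace transform is $O(e^{-b\sigma})$ is zero.

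\begin{lemma}\label{lem:local}
There are $\lambda_1\in(0,\frac14)$ and a $\B^3$--valued function $\hat W$, holomorphic near $\{|\lambda|\le\lambda_1\}$, such that
\[
W=\int_0^{\lambda_1}e^{-\lambda s}\hat W\,d\lambda+O(e^{-\lambda_1\sigma}).
\]
If $\iota=0$ then $\hat W=0$. If $\iota=1$ then $\hat W(0)=-c_0^{-1}\sigma_3\Phi$.
\end{lemma}

\begin{proof}
\emph{Step 1: a model solution.} Let $\iota=1$. For $\hat h$ holomorphic in $|\lambda|<\lambda_0$, put $\|h\|_n=(n-1)!\sup|\lambda|^{1-n}\|\hat h(\lambda)\|$. Then
\[
\|hk\|_{n+j}\le\|h\|_n\|k\|_j,\qquad\|h'\|_{n+1}=n\|h\|_n,\qquad\|h\|_n\le\lambda_0\|h\|_{n+1}.
\]
Let $a_0=c_0^{-1}s^{-2}$, $m_0=-a_0'\alpha$ and $\xi_0=-L_+^{-1}m_0'$. For $(a,m,\xi)=(a_0+a_1,m_0+m_1,\xi_0+\xi_1)$, the system \eqref{red} becomes
\begin{gather*}
a_1=\partial_s^{-2}\big(12s^{-2}a_1+6c_0a_1^2+\mathcal R_a\big),\\
m_1=-a_1'\alpha+\mathcal R_m,\qquad\xi_1=-L_+^{-1}m_1'+\mathcal R_\xi .
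\end{gather*}
We use the norm $\|a_1\|_4+\nu\|m_1\|_5+\nu^2\|\xi_1\|_6$, with $\nu>0$ small and fixed. The linear part is triangular, and $\|\partial_s^{-2}(12s^{-2}a_1)\|_4\le\frac{12}{20}\|a_1\|_4$. So it has norm less than $1$.

The other terms are bounded at the origin, uniformly for small $\lambda_0$. On bounded sets their Lipschitz constant is $O(\lambda_0^2)$, because the corrections are two orders smaller than $a_0,m_0,\xi_0$. So there is a fixed point if $\lambda_0$ is small.

Let $a_*,m_*,\xi_*$ be the Laplace transforms of this solution over $[0,\lambda_0/2]$. They satisfy \eqref{red} up to $O(e^{-c\sigma})$, and also the conclusions of Lemma \ref{lem:lead}. If $\iota=0$ we take $a_*=m_*=\xi_*=0$.

\emph{Step 2: comparison.} Take $\bar\sigma>0$ large and set $[h]_n=\sup_{\sigma>\bar\sigma}(\sigma-\bar\sigma)^n\|h\|$. Cauchy's estimate gives $[h']_{n+1}\le e(n+1)[h]_n$. Let $\delta a=a-a_*$, and similarly for the other quantities. Put
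\[
B_n=[\delta a]_n+n^{-1}[\delta m]_{n+1}+n^{-2}[\delta\xi]_{n+2}.
\]
By Lemma \ref{lem:lead}, $B_2$ and $[\delta a]_4$ are finite.

For a variable of weight $k$, the difference has $[\,\cdot\,]_{n+k-2}\lesssim n^{k-2}B_n$. The derivative of a term of order $j$ with respect to this variable is $O(\sigma^{k-j})$. So a term $\mathcal R$ of order $j$ satisfies $[\delta\mathcal R]_{n+j-2}\lesssim n^{j-2}B_n$. Moreover $[e^{-c\sigma}]_k\le(Ck)^k$. Since $6c_0(a+a_*)=12\iota s^{-2}+O(\sigma^{-4})$, we obtain
\[
[\delta a''-12\iota s^{-2}\delta a]_{n+4}\le Cn^4B_n+(Cn)^{n+4}.
\]
Let $\partial_s^{-2}$ now denote double integration from $+\infty$ along horizontal rays. For $k\ge4$, the operator $\partial_s^{-2}12s^{-2}$ has norm at most $12/20$ for $[\,\cdot\,]_k$. As $[\delta a]_4<\infty$, the function $\delta a$ is given by the Neumann series. So $[\delta a]_{n+2}\le Cn^2B_n+(Cn)^{n+2}$. The first two equations of \eqref{red} then give
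\[
B_{n+2}\le Cn^2B_n+(Cn)^{n+2}.
\]
Hence $B_n\le(Cn)^n$ for all even $n$. Optimizing in $n$, we find that $\delta a,\delta m,\delta\xi$ are $O(e^{-c\sigma})$.

Finally, $\Theta=-\int_s^\infty a$, and $U$ is a holomorphic function of $(\Theta,a,m,\xi)$. Only $\Theta=-\iota c_0^{-1}s^{-1}+\dots$ contributes to $\hat W(0)$. Since $W=U-\Phi+O(e^{-\sigma/4})$, the lemma follows.
\end{proof}

Let $\Sigma=\{|\lambda|\le\Lambda,\ \Re\lambda\ge0,\ \Im\lambda\ge0\}$. On the real axis, $R_0$ stands for the limit from above.

\begin{lemma}\label{lem:global}
$\hat W$ extends to a continuous function $\Sigma\to\mathcal Z$, holomorphic in the interior, such that
\begin{equation}\label{borel}
\hat W=-R_0(\lambda)\hat f,\qquad\hat f:=V\hat W+\hat{\mathcal N}(\hat W).
\end{equation}
Moreover, $W\equiv\int_0^\Lambda e^{-\lambda s}\hat W\,d\lambda$ and $f\equiv\int_0^\Lambda e^{-\lambda s}\hat f\,d\lambda$.
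\end{lemma}

\begin{proof}
By \eqref{inner} and Lemma \ref{lem:local}, \eqref{borel} holds on $[0,\lambda_1]$, hence in the disc $|\lambda|\le\lambda_1$. For $\lambda\ne0$ it is equivalent to the Volterra equation
\[
\hat W=-R_0(1+VR_0)^{-1}\hat{\mathcal N}(\hat W).
\]
If $\iota=0$ we extend $\hat W$ by zero. If $\iota=1$, take $z\in\Sigma$ with $|z|\ge\lambda_1/2$, and look for $w_z(\tau)=\hat W(z\tau)$, $\tau\in[0,1]$.

For $\tau\le\tau_0:=\lambda_1/(2\Lambda)$ this function is known. For $\tau\ge\tau_0$, the operator $R_0(1+VR_0)^{-1}:\B^1\to\mathcal Z$ at $\lambda=z\tau$ is uniformly bounded, by Lemma \ref{lem:wiener}. The norm
\[
\int_0^1e^{-L\tau}\|w\|_{\mathcal Z}\,d\tau+L^{-1}\sup_\tau e^{-L\tau}\|w\|_{\mathcal Z}
\]
is submultiplicative for convolution, and it is $O(1/L)$ on any bounded function. As $\mathcal N$ is quadratic, for large $L$ the contraction principle gives a unique continuous solution $w_z$. It is continuous in $z$, and holomorphic in the interior. By uniqueness, $w_z(\tau)$ depends only on $z\tau$. This is the extension.

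Let $W_*,f_*$ be the two Laplace transforms in the statement. Then
\[
W-W_*=G^+\eta_0(D)(f-f_*),\qquad(1-VG^+)(f-f_*)\equiv\mathcal N(W)-\mathcal N(W_*).
\]
The spectrum of $f-f_*$ is in $[\lambda_1,\infty)$. Apply Lemma \ref{lem:wiener} with $\eta$ supported in $(-\lambda_1,\lambda_1)$. Taking suprema on the line $\Re s=\sigma$, we get
\[
\sup\|f-f_*\|_{\B^1}\le o(1)\sup\|f-f_*\|_{\B^1}+Ce^{-\Lambda\sigma}\quad\text{as }\sigma\to\infty .
\]
So $f\equiv f_*$ and $W\equiv W_*$.
\end{proof}

\subsection{Non-vanishing of the radiation}

\begin{proof}[End of the proof of Theorem \ref{thm:liouville}]
If $\iota=0$, Lemma \ref{lem:global} gives $W\equiv0$. We assume $\iota=1$ and derive a contradiction.

Write $\hat W={}^t(\hat u,\hat v)$, $\hat f={}^t(\hat f_1,\hat f_2)$ and $\kappa=\sqrt{1-\lambda}$, with $\Re\kappa\ge0$. Let $\Gamma(\lambda)$ be the integral in \eqref{tail} for $f=\hat f_1(\lambda)$. Say that a function on $\Sigma$ has \emph{rate} $b$ if it is $O(e^{-b|x|})$ uniformly in $\lambda$. Since $\hat v$ and $\phi$ have rate $\beta$, and $\hat u$ is bounded, $\hat f$ has rate $\beta$.

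By \eqref{inner}, the Laplace transform over $[0,\Lambda]$ of $(R_0(\lambda+\im0)-R_0(\lambda-\im0))\hat f$ is $O(e^{-\Lambda\sigma})$. So this function is zero. By \eqref{tail}, this means
\[
\Gamma(\lambda)=0\quad\text{for }1<\lambda<\Lambda .
\]

Suppose that $\hat f$ has rate $b$. The set $\Sigma_b=\Sigma\cap\{\Re\kappa<b\}$ is convex, being the intersection of $\Sigma$ with the interior of a parabola. The function $\kappa^{-1}\sinh\kappa\rho$ is entire in $\lambda$. So $\Gamma$ is continuous in $\Sigma_b$ and holomorphic in its interior. It vanishes on a boundary segment, hence
\begin{equation}\label{gammazero}
\Gamma=0\quad\text{in }\Sigma_b .
\end{equation}

Let $b'<b''<\min(b,1)$. We claim that $\hat W$ has rate $b'$. Where $\Re\kappa\le b''$, the bound for $\hat u$ follows from \eqref{tail} and \eqref{gammazero}. Where $\Re\kappa\ge b''$, it follows from the decay of the kernel $e^{-\kappa|x|}/(4\pi|x|)$. The bound for $\hat v$ follows in the same way from $\Re\sqrt{1+\lambda}\ge1$.

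Now $\F$ vanishes to third order at $0$, and $\phi$ has rate $b'$. So $\hat f$ has rate $3b'$. After finitely many repetitions, $\hat f$ has rate $b=5/2$.

For this $b$ we have $0\in\Sigma_b$, so $\Gamma(0)=0$. By \eqref{tail}, $\hat u(0)=-c_0^{-1}\phi$ is $O(e^{-2|x|})$. On the other hand $\phi>0$, $L_-\phi=0$ and $g(\phi^2)\to0$ at infinity. So $\phi\gtrsim e^{-3|x|/2}$ by the comparison principle. This is a contradiction.
\end{proof}

\section{Analyticity in time}\label{sec:strip}

\subsection{Regular solutions}

Let $u$ be a solution with $\mathrm{dist}_{H^1}(u(t),\mathcal T)\le\epsilon$ for $t\ge0$. For $t<0$ we put $\bu(t)=\bu(0)$. Let $\vartheta=-\im\Theta[\bu]$ be a continuous determination of the phase. Equation \eqref{vec} gives $|\dot\vartheta|\lesssim\epsilon$. We define
\[
\theta=\chi(D)\vartheta,\qquad\bu=e^{\im\theta\sigma_3}(\Phi+W).
\]
The function $\theta$ is entire, and $|\theta-\vartheta|\lesssim\epsilon$ on $\R$. We have
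\begin{equation}\label{apriori}
|\dot\theta(t)|\lesssim\epsilon e^{|\Im t|},\qquad\sup_{t\in\R}\|W\|_{H^1}+\|W\|_{Z,[0,\infty)}\lesssim\epsilon .
\end{equation}
The last bound follows from the Strichartz estimates \cite{KT} on unit intervals and the first estimate of Lemma \ref{lem:nonlin}. The same argument shows that a solution continues as long as it stays near $\mathcal T$. It also shows that $\bff:=1_{\{t\ge0\}}\F(\bu)$ satisfies $\|\bff\|_{Y_1,\R}\lesssim1$. From $\im\vartheta=\im\theta+\Theta[\Phi+W]$ we get
\begin{equation}\label{gauge}
\im(1-\chi(D))\theta=\chi(D)\Theta[\Phi+W].
\end{equation}

Let $S_y=\{|\Im t|\le y\}$. A point of $S_y$ is \emph{over} an interval $I$ if its real part is in $I$. Holomorphic functions on $S_y$ are understood to be continuous up to the boundary. A small constant $\delta>0$ will be fixed in Proposition \ref{prop:step}. Implicit constants do not depend on it.

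\begin{definition}
We say that $u$ is \emph{$y$--regular} on $I\subset[0,\infty)$ if $|\dot\theta|\le\delta$ in $S_y$ over $I$, and $W=W_1+W_2+W_3$ on $I$, where $W_1,W_2$ are holomorphic in $S_y$, real on $\R$, and
\begin{gather*}
\|W_1(t)\|_{\B^3}\le\delta,\qquad\|W_2(t)\|_{Z_0}\le\delta e^{-\Lambda_0(y-|\Im t|)}\qquad(t\in S_y),\\
\|W_3\|_{Z,I}\le\delta e^{-\Lambda y}.
\end{gather*}
\end{definition}

Thus $W_1$ is the localized part, $W_2$ is the radiation which it generates, and $W_3$ is an error.

Throughout this section $y$ is large and $\ell\ge e^y$. We write $I'$ for $I$ with a segment of length $C\ell$ removed at each end. The absolute constant $C$ may increase finitely many times. A quantity is \emph{negligible} if it is $O(\ell^{-N})$ for every $N$. It stays so after multiplication by $e^{Cy}$. In particular, the tails beyond distance $\ell$ of rapidly decreasing kernels give negligible contributions, which we omit.

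Let $\zeta$ be the convolution of $(\pi\ell)^{-1/2}e^{-t^2/\ell}$ with the indicator function of $I$ shortened by $\ell$ at each end. It is entire, and $|\zeta|\le2$ in $S_{y+2}$. In this strip $\zeta$ is negligible over $\R\setminus I$, and $1-\zeta$ is negligible over $I'$. We will use three facts about a function $h$ which is holomorphic and $O(e^{Cy})$ in $S_y$.
\begin{itemize}
\item[(a)] If $\|h\|\le\eta$ over $I$, then $\|\zeta h\|\le2\eta$ in $S_y$ and $\zeta h=h$ over $I'$, up to negligible errors.
\item[(b)] If $\|h\|_X\lesssim1$ over $I$ and $\|h\|_{X,I}\lesssim e^{-by}$, then $\|h(t)\|_X\lesssim e^{-b(y-|\Im t|)}$ in $S_{y-2}$ over $I'$. This follows from the three lines theorem for $t\mapsto(\zeta h)(t+\cdot)\in L^2((0,1),X)$ and the mean value property. It remains true with $\ell$ replaced by $e^{y/8}$.
\item[(c)] If $\eta\in C_c^\infty$ equals $1$ on $[-b,b]$ and $b'<b$, then $\|(1-\eta(D))h\|\lesssim e^{-b'y}\sup_{S_y}\|h\|$ on $\R$. This follows by shifting the positive and negative frequency parts to the two boundary lines.
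\end{itemize}

Let $u$ be $y$--regular on $I$. Since $\dot\theta$ has bounded spectrum, it is reproduced by an entire, rapidly decreasing kernel. So $|\dot\theta|\lesssim\delta$ in $S_{y+1}$ over $I'$. We replace $\theta$ by a primitive of $\zeta\dot\theta$, with $\zeta$ built on $I'$. This changes $\theta$ by a negligible amount over a smaller interval, again called $I'$. It also gives
\begin{equation}\label{global}
|\dot\theta|\lesssim\delta,\qquad|\Im\theta|\lesssim\delta y\qquad\text{in all of }S_{y+1}.
\end{equation}

\subsection{Consequences of regularity}

\begin{lemma}\label{lem:reg}
Let $\delta$ be small, $\epsilon\le\delta$ and $y\ge y_0(\delta)$. Let $u$ be $y$--regular on $I$.
\begin{enumerate}
\item On $I$ we have $\F(\Phi+W)=\F(\Phi)+f_1+f_2$, where
\[
f_1=\F(\Phi+W_1)-\F(\Phi)+\F'(\Phi+W_1)W_2
\]
is holomorphic in $S_y$, and
\begin{gather*}
\sup_{S_y}\|f_1-V(W_1+W_2)\|_{\B^1}+e^{\Lambda y}\|f_2-VW_3\|_{Y,I}\lesssim\delta^2,\\
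\|f_2\|_{Y_1,I}\lesssim e^{-\Lambda_0y}.
\end{gather*}
\item $\|(1-\psi(D))\bff\|_{Y_1,I'}\lesssim e^{-\Lambda_0y}$.
\item Let $(\Theta,a,\xi,m)$ be the coordinates of $e^{\im\theta\sigma_3}(\Phi+W_1)$, as in Section \ref{sec:mod}. For $t_0\in I'$ and $t\in S_{y-4}$ with $|\Re t-t_0|\le e^{y/7}$,
\[
|a(t)-a(t_0)|+\|\xi(t)\|_{H^2}+\|m(t)\|_{H^2}\lesssim(y-|\Im t|)^{-3/2}.
\]
\item For $t,t'\in S_{y+1}$ with $t$ over $I'$,
\begin{equation}\label{phase}
|e^{\pm\im(\theta(t)-\theta(t'))}|\lesssim\<\Re(t-t')\>^{1/10}e^{C\delta|\Im(t-t')|}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
1. Put $U_1=\Phi+W_1$ and $w=W_2+W_3=W-W_1$. Then $\|w\|_{H^1}\lesssim\delta$ and $\|w\|_{Z,I}\lesssim\delta e^{-\Lambda_0y}$. The operator $\F'(U_1)-V:Z\to\B^1$ has norm $O(\delta)$, which gives the bound for $f_1$. We have $f_2=\F'(U_1)W_3+\mathcal R$, with $\mathcal R$ as in Lemma \ref{lem:nonlin}. That lemma gives the other two bounds, because $\frac75\Lambda_0>\Lambda$.

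2. On $I'$ we have $\bff=e^{\im\theta\sigma_3}(\F(\Phi)+f_1)+e^{\im\theta\sigma_3}f_2$. The first term is holomorphic and $O(e^{C\delta y})$ in $S_y$, by \eqref{global}. Apply (c) with $b=0.98$ and $b'=0.975$.

3. We check the hypotheses of Lemma \ref{lem:slow} in the rectangle
\[
\Omega=\{|\Re t-t_0|<2e^{y/7},\ |\Im t|<y-3\}.
\]
The coordinates are $O(\delta)$ there, since $a=\dot\theta-\im\partial_t\Theta[U_1]$. Up to the factor $e^{-\Theta[U_1]\sigma_3}$, the residual is
\[
\mathcal E=(H_0+\dot\theta-\im\sigma_3\partial_t)U_1+\F(U_1).
\]
It is holomorphic and bounded in $\B^1$ in $S_{y-1}$. On $I'$, equation \eqref{vec} gives
\[
\mathcal E=-(H_0+\dot\theta-\im\sigma_3\partial_t)w-\F(U_1+w)+\F(U_1).
\]
Let $J\subset I'$ be a unit interval. On $J\times\{|x|<y\}$, the function $\mathcal E$ is $O(y^{3/2}e^{-\Lambda_0y})$ in $H^{-1}_{t,x}$ and bounded in $H^1_{t,x}$. On $|x|>y$ it is $O(e^{-\beta y})$ in $L^2$. So $\|\mathcal E\|_{L^2,I'}\lesssim e^{-cy}$. By (b), $\|\mathcal E\|_{L^2}\lesssim e^{-c(y-|\Im t|)}$ in $\Omega$.

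Next let $R=e^{y/3}$. The local mass $\frac12\int\chi(|x|/R)|u|^2dx$ has time derivative $O(1/R)$. It differs from $M=\frac12\int|U_1^{(1)}|^2dx$, where $U_1^{(1)}$ is the first component, by $O(R^{3/2}\|w\|_{L^\infty}+e^{-y})$. So for some constant $M_0$,
\[
\|M-M_0\|_{\C,\{|t-t_0|\le e^{y/6}\}}\lesssim e^{-y/6}.
\]
The holomorphic extension of $M$ is bounded in $S_y$. By (b), $|M-M_0|\lesssim e^{-(y-|\Im t|)/6}$ in $\Omega$. Lemma \ref{lem:slow} now gives statement 3.

4. Integrate $\dot\theta=a+\im\partial_t\Theta[U_1]$ vertically from the real axis. We use statement 3 in $S_{y-4}$, and \eqref{global} beyond. Since $\varrho^{-3/2}$ is integrable at infinity and $\Theta[U_1]$ is bounded, we get
\[
\Im\theta(t)=a(t_0)\Im t+O(1)\quad\text{for }t\in S_{y+1},\ |\Re t-t_0|\le e^{y/7}.
\]
This proves \eqref{phase} when $|\Re(t-t')|\le e^{y/7}$. Otherwise it follows from \eqref{global}, because $e^{C\delta y}\le e^{y/70}$.
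\end{proof}

\subsection{Widening the strip}

\begin{proposition}\label{prop:step}
There are $\delta,y_0,\epsilon_0>0$ with the following property. Let $\epsilon\le\epsilon_0$, $y\ge y_0$ and $\ell\ge e^y$. Suppose that $u$ is $y$--regular on $I$ and that, for both signs,
\begin{equation}\label{weak}
\|\bu-G_\ell^\pm\bff\|_{Z,I}\le e^{-\Lambda'y}.
\end{equation}
Then $u$ is $(y+1)$--regular on $I'$.
\end{proposition}

\begin{proof}
Fix $\delta$ small. If the statement is false, there is a sequence of counterexamples with $\epsilon\to0$ and $y\to\infty$. We omit the index, and $o(1)$ refers to this sequence. Put $G_\theta^\pm=e^{-\im\theta\sigma_3}G_\ell^\pm e^{\im\theta\sigma_3}$. By \eqref{weak},
\begin{equation}\label{eqW}
\Phi+W=G^\pm_\theta(\F(\Phi)+f_1+f_2)+O(e^{-\Lambda'y})\quad\text{in }\|\cdot\|_{Z,I'} .
\end{equation}
By \eqref{phase} and Lemma \ref{lem:green}, over $I'$ the kernel of $G^\pm_\theta$ on horizontal lines is $O(\<\tau\>^{-11/10})$ in $\mathcal L(\B^1,H^1+Z_0)$.

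\emph{Step 1: the low frequencies.} We claim that, uniformly over $I'$,
\begin{equation}\label{low}
\dot\theta=o(1)\ \text{ in }S_{y+1},\qquad\|V\chi(D)W_1\|_{\B^1}=o(1)\ \text{ in }S_y .
\end{equation}
Choose arbitrary points $t_0\in I'$, and write $t=t_0+\im y-\im s$, so that $\sigma=y-\Im t$. Along a subsequence, the functions $\theta(t)-\theta(t_0+\im y)$, $W_1$ and $W_2$ converge locally uniformly in $\sigma>0$. The convergence of $W_1$ is in $W^{1,\infty}$, and that of $W_2$ is locally uniform in $x$. So $f_1$ converges weakly in $\B^1$. We denote the limits by the same letters.

Before the limit, the holomorphic function
\[
\Phi+W_1+W_2-G_\theta^\pm(\F(\Phi)+f_1)
\]
is bounded in $H^1+Z$ over $I'$. By \eqref{eqW} it is $O(e^{-\Lambda y})$ on the real interval $I'$. By (b) it is $O(e^{-\Lambda\sigma})$ for $2\le\sigma\le y$. We pass to the limit by dominated convergence. The same bound then holds for the limits, with $G_\ell^\pm$ replaced by $G^\pm$.

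Also before the limit, $a(t_0)=O(\epsilon+1/y)$, by \eqref{apriori} and Cauchy's estimate. So by Lemma \ref{lem:reg}, the coordinates $a,\xi,m$ of the limit $e^{\im\theta\sigma_3}(\Phi+W_1)$ are $O(\sigma^{-3/2})$. Its phase $\im\theta+\Theta[\Phi+W_1]$ therefore tends uniformly to a constant as $\sigma\to\infty$. Adding a constant to $\theta$, we make this constant $0$. In particular $\theta$ is bounded for large $\sigma$.

It follows that the functions
\[
e^{\im\theta\sigma_3}(\Phi+W_1+W_2)-\Phi,\qquad e^{\im\theta\sigma_3}(\F(\Phi)+f_1)-\F(\Phi)
\]
tend to $0$ as $\sigma\to\infty$, in $L^\infty$ and in $\B^1$ respectively. They satisfy \eqref{inner}, since the terms quadratic in $W_2$ are $O(e^{-2\Lambda_0\sigma})$. Theorem \ref{thm:liouville} gives
\begin{equation}\label{trivial}
e^{\im\theta\sigma_3}(\Phi+W_1)=\Phi+O(e^{-\Lambda_0\sigma}).
\end{equation}

We now pass to the limit in \eqref{gauge}. Replacing $W$ by $W_1$ there produces an error $O(e^{(1/2-\Lambda_0)y})$ in $S_y$ over $I'$, because the spectrum of $\chi(D)$ is in $(-\frac12,\frac12)$. So the limits satisfy
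\[
\im\theta=\chi(D)\big(\im\theta+\Theta[\Phi+W_1]\big).
\]
By \eqref{trivial}, the bracket has spectrum in $[\Lambda_0,\infty)$. Hence $\theta=0$, and then $\chi(D)W_1=0$.

As the points $t_0$ were arbitrary, \eqref{low} holds on the line $\Im t=y-1$. By reality it holds on the opposite line, and by (a) and the maximum principle it holds in between. It extends to the stated strips because the functions have bounded spectrum.

Use \eqref{low} for bounded $|t-t'|$, and \eqref{phase} for large $|t-t'|$. For $t,t'\in S_{y+1}$ with $t$ over $I'$, we get
\begin{equation}\label{phase2}
|e^{\im(\theta(t')-\theta(t))\sigma_3}-1|\le o(1)\<\Re(t-t')\>^{1/8}e^{|\Im(t-t')|/500}.
\end{equation}

\emph{Step 2: the other frequencies.} For a function $h:\R\to\B^1$ and an interval $J$, set
\[
[h]_J=\inf\Big\{\sup_{S_y}\|h_1\|_{\B^1}+e^{\Lambda y}\|h-h_1\|_{\B^1,J}:\ h_1\text{ holomorphic in }S_y\Big\}.
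\]
For $\mathcal K\in L^1(\R,\mathcal L(\B^1))$, splitting the kernel gives
\begin{equation}\label{conv}
[\mathcal K*h]_{J'}\le\|\mathcal K\|_{L^1}[h]_J+\|\mathcal K\|_{L^1(|t|>\ell)}[h]_\R .
\end{equation}

Take $h=V(W_1+W_2)+1_IVW_3$. It equals $VW$ on $I$, and $[h]_\R\lesssim\delta$. The function $\chi(D)(h-VW_1)$ is entire and $O(e^{(1/2-\Lambda_0)y})$ in $S_y$. So $[\chi(D)h]_{I'}=o(1)$, by \eqref{low} and (a).

By \eqref{phase2}, over $I'$ the kernel of $V(G_\theta^+-G^+)$ is bounded in $\mathcal L(\B^1)$ by a function of $\tau$ with integral $o(1)$. Multiply \eqref{eqW} by $V$. Using $G^+\F(\Phi)=\Phi$, statement 1 of Lemma \ref{lem:reg}, Lemma \ref{lem:green} and (a), we find
\[
[(1-VG^+)h]_{I'}\le C\delta^2+o(1).
\]
Lemma \ref{lem:wiener} with $\eta=\chi$, together with \eqref{conv}, now gives $[h]_{I'}\le C\delta^2+o(1)$.

Using statement 1 of Lemma \ref{lem:reg} again, we obtain on $I'$ a new decomposition $\F(\Phi+W)=\F(\Phi)+\tilde f_1+\tilde f_2$. Here $\tilde f_1$ is holomorphic in $S_y$, and
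\[
\sup_{S_y}\|\tilde f_1\|_{\B^1}+e^{\Lambda y}\|\tilde f_2\|_{Y,I'}\le\nu:=C\delta^2+o(1).
\]

\emph{Step 3: the new decomposition.} Let $\mathbf h=e^{\im\theta\sigma_3}(\F(\Phi)+\tilde f_1)$ and $\psi_2(\lambda)=\psi(\lambda/2)-\psi(\lambda)$. Define
\begin{gather*}
\tilde W_1=e^{-\im\theta\sigma_3}G^+\psi(D)\mathbf h-\Phi,\qquad
\tilde W_2=e^{-\im\theta\sigma_3}G_\ell^+\psi_2(D)\mathbf h,\\
\tilde W_3=W-\tilde W_1-\tilde W_2 .
\end{gather*}
The first two functions are holomorphic and $O(e^{Cy})$ in $S_{y+1}$. We estimate them at a point $t\in S_{y+1}$ over $I'$.

In the convolution defining $\tilde W_1$, integrate along the horizontal line of $S_y$ closest to $t$. Statement 3 of Lemma \ref{lem:green}, \eqref{phase2} and $G^+\psi(D)\F(\Phi)=\Phi$ give $\|\tilde W_1(t)\|_{\B^3}\le C\nu+o(1)$.

Split $\psi_2=\psi_2^++\psi_2^-$ according to the sign of $\lambda$. Since $\psi_2^+$ is supported in $[0.98,2]$, statement 2 of Lemma \ref{lem:green} shows that the kernel of $G_\ell^+\psi_2^+(D)$ at the point $\tau-\im\varrho$, $\varrho\ge-1$, is
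\[
O(e^{-0.975\varrho}\<\tau\>^{-6/5})\quad\text{in }\mathcal L(\B^1,Z_0).
\]
Its integral in $\tau$ is zero. For $\psi_2^+$ we integrate along the line $\Im t'=y$, and for $\psi_2^-$, symmetrically, along $\Im t'=-y$. By \eqref{phase2} and the vanishing of the integral, the contribution of $\F(\Phi)$ carries a factor $o(1)$. Therefore
\[
\|\tilde W_2(t)\|_{Z_0}\le(C\nu+o(1))e^{-\Lambda_0(y-|\Im t|)}.
\]

Finally, by \eqref{weak}, on $I'$ we have
\[
e^{\im\theta\sigma_3}\tilde W_3=G_\ell^+\big(e^{\im\theta\sigma_3}\tilde f_2+(1-\psi(D/2))\mathbf h\big)+(G_\ell^+-G^+)\psi(D)\mathbf h+O(e^{-\Lambda'y}).
\]
By (c) and Lemma \ref{lem:green}, $\|\tilde W_3\|_{Z,I'}\le(C\nu+o(1))e^{-\Lambda y}$.

Multiply $\tilde W_1$ and $\tilde W_2$ by $\zeta$, so that their bounds hold in all of $S_{y+1}$. Then replace each by $\frac12(\tilde W_j(t)+\sigma_1\overline{\tilde W_j(\bar t)})$, so that they are real on $\R$. Together with \eqref{low}, this gives the conditions of $(y+1)$--regularity on $I'$, with $C\delta^2+o(1)$ in place of $\delta$. For $\delta$ small this is less than $\delta$, a contradiction.
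\end{proof}

\begin{corollary}\label{cor:iter}
If $\epsilon_0$ is small enough, there is $C_1$ with the following property. Let $y\ge y_0$ be an integer and $\ell\ge e^y$. Suppose that \eqref{weak} holds on $[t_0-C_1y\ell,t_0+C_1y\ell]\subset[0,\infty)$. Then $u$ is $y$--regular on an interval $I$ with $[t_0-\ell,t_0+\ell]\subset I'$.
\end{corollary}

\begin{proof}
We may take $y_0$ to be an integer. By \eqref{apriori}, if $\epsilon_0$ is small then $u$ is $y_0$--regular on $[0,\infty)$, with $W_1=W_2=0$. Apply Proposition \ref{prop:step} at the levels $y_0,\dots,y-1$, with the same $\ell$.
\end{proof}

\section{Relaxation to a ground state}\label{sec:relax}

\subsection{Decay of the radiating part}

Let $u$ be as in Theorem \ref{thm:main}. The function $e^{\im t\sigma_3H_0}\bu(t)$ is bounded in $H^1$. Tested against a Schwartz function, its time derivative is $O(t^{-3/2})$, because $\bff\in L^\infty_tL^1$. So it converges weakly to a limit $\bu_+={}^t(u_+,\bar u_+)$, and for $t\ge0$
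\begin{equation}\label{duhamel}
\bu=e^{-\im t\sigma_3H_0}\bu(0)+G^+\bff=e^{-\im t\sigma_3H_0}\bu_++G^-\bff .
\end{equation}
Let $\rho_j$ be the sum of the $L^2([j,j+1],Z)$ norms of the two free waves in \eqref{duhamel}. By the endpoint Strichartz estimate \cite{KT}, $\sum\rho_j^2<\infty$. Put
\[
\bff^{\rm r}=(1-\psi(D))\bff,\qquad h_j=\|\bff^{\rm r}\|_{L^2([j,j+1],Y_1)} .
\]
The sequence $h$ is bounded, and it decreases rapidly as $j\to-\infty$.

\begin{lemma}\label{lem:decay}
We have $h\in l^{15/4}$. Moreover, for each integer $y\ge y_0$ there is $\ell$ such that Corollary \ref{cor:iter} applies at all large $t_0$.
\end{lemma}

\begin{proof}
Suppose that $h\in l^r$, with $2\le r\le\infty$, and put $b=(\frac12+\frac1r)^{-1}$. The $L^1\to L^\infty$ dispersive estimate and H\"older's inequality give
\[
\|(G^\pm-G_\ell^\pm)\bff^{\rm r}\|_{Z,\R}\lesssim\ell^{-1/b}.
\]
By Lemma \ref{lem:green}, the same bound holds with $\bff$ in place of $\bff^{\rm r}$.

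Choose $\ell=Ce^{b\Lambda'y}$ with $C$ large. By \eqref{duhamel}, condition \eqref{weak} holds on every interval of $[0,\infty)$ which meets only segments $[j,j+1]$ with $\rho_j\le\frac14e^{-\Lambda'y}$. The number of exceptional $j$ is $O(e^{2\Lambda'y})$. Taking $r=\infty$, this proves the second assertion.

By Corollary \ref{cor:iter} and statement 2 of Lemma \ref{lem:reg},
\[
\#\{j\ge0:\ h_j>Ce^{-\Lambda_0y}\}\lesssim y\,e^{(2+b)\Lambda'y}.
\]
Summing over $y$, we get $h\in l^{\tilde r}$ for every $\tilde r>(2+b)\Lambda'/\Lambda_0$. For $r=\infty$ we have $b=2$, and this threshold is less than $4.3$. So we can repeat the argument with $r=5$ and $b=10/7$. The threshold is then less than $3.7$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\bu^{\rm e}=G^+\psi(D)\bff$. Since $\bff\in L^\infty_tL^{6/5}$, Lemma \ref{lem:green} shows that $\bu^{\rm e}$ is bounded in $H^1\cap L^{6/5}$. So $\mathbf z(t)=e^{\im t\sigma_3H_0}(\bu-\bu^{\rm e})(t)$ converges weakly in $H^1$ to $\bu_+$. It satisfies
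\[
\dot{\mathbf z}=-\im\sigma_3e^{\im t\sigma_3H_0}\bff^{\rm r}.
\]
Let $0<t<T$. We use the dispersive estimate for distant times and the Strichartz estimate for nearby times. We get
\[
\big|(\mathbf z(t)-\mathbf z(0),\mathbf z(T)-\mathbf z(t))_{H^1}\big|\lesssim\sum_{j\le t,\ k\ge t-1}\<k-j\>^{-3/2}h_jh_k .
\]
The exponent dual to $15/4$ is $15/11$, and $\frac32\cdot\frac{15}{11}>2$. By H\"older's inequality in the pair $(j,k)$, the sum is at most
\[
C\|h\|_{l^{15/4}}\|h\|_{l^{15/4}(k\ge t-1)},
\]
which tends to $0$ as $t\to\infty$. Letting first $T\to\infty$, we find $(\mathbf z(t)-\mathbf z(0),\bu_+-\mathbf z(t))_{H^1}\to0$. By weak convergence, also $(\bu_+-\mathbf z(0),\bu_+-\mathbf z(t))_{H^1}\to0$. Subtracting, we conclude that $\mathbf z(t)\to\bu_+$ in $H^1$.

It remains to identify $\bu^{\rm e}$. Let $t_0\to\infty$. By Lemma \ref{lem:decay}, $u$ is $y$--regular near $t_0$ with $y\to\infty$. Statements 1 and 3 of Lemma \ref{lem:reg} give real numbers $\gamma$ and $\omega=1+a(t_0)$, depending on $t_0$, such that
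\[
\bff(t_0+\tau)-e^{\im(\gamma+(\omega-1)\tau)\sigma_3}\F(\Phi_\omega)\to0\quad\text{in }L^2_{\rm loc}(\R_\tau,Y_1).
\]
Applying $G^+\psi(D)$, we get $\bu^{\rm e}(t_0)-e^{\im\gamma\sigma_3}\Phi_\omega\to0$ in $H^1$.

Thus the $H^1$ distance from $u(t)-e^{\im t\Delta}u_+$ to the manifold of ground states tends to $0$. Projecting on this manifold, we obtain continuous functions $\gamma(t),\omega(t)$ with
\[
u(t)-e^{\im t\Delta}u_+-e^{\im\gamma(t)}\phi_{\omega(t)}\to0\quad\text{in }H^1 .
\]
Conservation of mass gives $q(\omega(t))\to Q(u)-Q(u_+)$. The level sets of $q$ near $\omega_*$ have at most two points, so $\omega(t)$ converges. This proves \eqref{scatter}. Since $e^{\im t\Delta}u_+$ tends to $0$ weakly in $H^1$ and strongly in $L^4\cap L^6$, \eqref{decouple} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:well}]
Let $P(\omega)=d(\omega)-\omega Q(u)$, so that $P'=q-Q(u)$. Then $P$ has a local maximum at $\omega_-$ and a local minimum at $\omega_+$, with $P(\omega_\pm)=E(\phi_{\omega_\pm})$. By \eqref{min},
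\[
|\omega_\pm-\omega_*|\sim\mu,\qquad P(\omega_-)-P(\omega_+)\sim P(\omega_-)-P(\omega_*)\sim\mu^3 .
\]
As long as $u(t)$ is near $\mathcal T$, \eqref{coerc} gives
\[
P(\omega(u(t)))+c\|w(t)\|_{H^1}^2\le E(u)<P(\omega_-).
\]
So $\omega(u(t))$ never reaches $\omega_-$. Hence $|\omega(u(t))-\omega_*|\lesssim\mu$ and $\|w(t)\|_{H^1}^2\lesssim\mu^3$. The solution is therefore global and stays within $C\mu$ of $\mathcal T$, and Theorem \ref{thm:main} applies.

By \eqref{scatter} and \eqref{coord}, $\omega(u(t))\to\omega_\infty$. So $\omega_\infty\ge\omega_-$. On $[\omega_-,\omega_*]$ the function $E(\phi_\omega)$ increases, since its derivative is $-\omega q'(\omega)$. But \eqref{decouple} gives $E(\phi_{\omega_\infty})\le E(u)<E(\phi_{\omega_-})$. Hence $\omega_\infty>\omega_*$. From $q(\omega_\infty)\le Q(u)$ we get $\omega_\infty\le\omega_+$.

Finally, by \eqref{decouple},
\[
\tfrac12\|\nabla u_+\|_{L^2}^2+\omega_\infty Q(u_+)=E(u)-P(\omega_\infty)\lesssim\mu^3 .
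\]
By the convexity of $q$, we then have $\mu(\omega_+-\omega_\infty)\lesssim q(\omega_+)-q(\omega_\infty)=Q(u_+)\lesssim\mu^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
1. The ground state $\phi_\omega$ lies in the open set $\mathcal U$. As $u(0)\to\phi_\omega$, we have $E(u)-P(\omega_+)\to0$. So by the previous proof $u$ stays near the orbit of $\phi_\omega$, with $u_+\to0$ and $\omega_\infty\to\omega$.

2. Since $\phi$ is a critical point of $E+\omega_*Q$,
\[
E(u_0)-P(\omega_*)\lesssim\|u_0-\phi\|_{H^1}^2\le c^2\mu^3 .
\]
For small $c$ this gives $E(u_0)<P(\omega_-)$. Also $|\omega(u_0)-\omega_*|\lesssim\mu^{3/2}$, so $\omega(u_0)>\omega_-$. For $u_0=\phi+\eta v$ we have $\mu^2\sim\eta$, so the condition holds for small $\eta$.

3. This follows from \eqref{decouple}, since $q(\omega_\infty)\ge q(\omega_*)$.

4. The trajectory is precompact in $H^1$, so $u_+=0$. By recurrence and \eqref{scatter}, $u(0)$ lies on the orbit of $\phi_{\omega_\infty}$.
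\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:green}}

For statement 1, split $f$ into pieces supported in unit intervals. The pieces near $t$ are controlled by the endpoint Strichartz estimate $L^2W^{1,6/5}\to L^2W^{1,6}$ \cite{KT}. The others are controlled by $\|e^{\im t\Delta}\|_{L^{10/9}\to L^{10}}\lesssim|t|^{-6/5}$.

The dispersive estimates also give statement 2 for the part of the kernel with $|\tau|\gtrsim1$. The remaining part is bounded on $H^1$. After multiplication by $\eta(\lambda)$, an integration by parts in $\tau$ shows that its symbol is smooth in $\lambda$ with values in $\mathcal L(H^1,H^3)$. Since $H^3\subset Z_0$, statement 2 follows.

On the support of $\psi$, the kernel of $R_0(\lambda)$ is smooth in $\lambda$ and decays faster than $e^{-|x|/10}$. This gives the first part of statement 3. For the second part, integrate by parts repeatedly in
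\[
\int_{\pm\tau>0}(1-\chi(\tau/\ell))e^{-\im\tau(\sigma_3H_0-\lambda)}d\tau .
\]
Each integration gains a factor $\ell^{-1}(\sigma_3H_0-\lambda)^{-1}$, while each derivative in $\lambda$ costs a factor $\ell$.\qed

\subsection{Proof of Lemma \ref{lem:wiener}}

Continuity follows from the explicit kernel of $R_0$. The operator $VR_0(\lambda)$ is compact in $\B^1$. Suppose that $f+VR_0(\lambda)f=0$. Then $W=R_0(\lambda)f$ solves $\mathcal HW=\lambda W$.

If $\lambda\notin(-\infty,-1]\cup[1,\infty)$, then $W\in L^2$. If $\lambda=\pm1$, then $W=O(|x|^{-1})$. If $\lambda$ is real and $|\lambda|>1$, we use that $V$ is real and symmetric, so that
\[
\Im(f,R_0f)_{L^2}=-\Im(VW,W)_{L^2}=0 .
\]
The left side is a nonzero multiple of $|\Gamma|^2$, where $\Gamma$ is the integral \eqref{tail} for the oscillating component. So $\Gamma=0$, and $W\in L^2$ by \eqref{tail}. In all cases Assumption \ref{ass} gives $W=0$ when $\lambda\ne0$. Invertibility follows from the Fredholm alternative.

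The kernel of $VG^+$ is continuous in norm for $t\ne0$, and it belongs to $L^1(\R,\mathcal L(\B^1))$ by Lemma \ref{lem:green}. The last assertion is then the operator valued form of Wiener's lemma \cite{BoPh}. Near each real $\lambda\ne0$, and near infinity, a Neumann series shows that $(1+VR_0)^{-1}-1$ coincides with the Fourier transform of an $L^1$ function. A finite partition of unity on the support of $1-\eta$ gives $\mathcal K$.\qed

\subsection{Proof of Lemma \ref{lem:nonlin}}

On real vectors, $|D^j\F(U)|\lesssim|U|^{3-j}+|U|^{5-j}$ for $j\le3$. Also $|U|_1\lesssim e^{-\beta|x|}$. So Taylor's formula gives
\[
|\mathcal R|_1\lesssim\mathcal V\,|w|_1,\qquad\mathcal V=e^{-\beta|x|}|w|+|w|^2+|w|^4 .
\]
By Sobolev's inequality,
\[
\|\mathcal V\|_{L^1\cap L^{3/2}}\lesssim\|w\|_{H^1},\qquad\|\mathcal V\|_{L^{5/4}}\lesssim\|w\|_{L^\infty}^{2/5}.
\]
Multiplication by $L^1\cap L^{3/2}$ maps $L^6+L^\infty$ to $L^1\cap L^{6/5}$. Multiplication by $L^{5/4}$ maps $L^{10}\cap L^{30}$ to $L^{10/9}\cap L^{6/5}$. Both estimates follow.\qed

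\end{document}
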